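\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}

\title[Weierstrass-type functions with Lipschitz generators]{A dichotomy for Weierstrass-type functions with Lipschitz generators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
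Let $\phi$ be a periodic Lipschitz function, let $b>1$ be real and let $\lambda\in(1/b,1)$. We show that $W(x)=\sum_{n\ge0}\lambda^n\phi(b^nx)$ is either Lipschitz or has a graph of Hausdorff dimension $2+\log_b\lambda$. For the countably many $b$ such that $1/b$ is an algebraic integer, we have to assume that $\phi$ is piecewise smooth, or else discard countably many $\lambda$. The dichotomy is false for H\"older $\phi$ of any exponent less than one.
\end{abstract}

\maketitle

\section{Introduction}
This paper is concerned with the Hausdorff dimension of the graph of
\begin{equation}\label{eq:W}
W(x)=W^\phi_{\lambda,b}(x)=\sum_{n=0}^\infty\lambda^n\phi(b^nx),\qquad x\in\R,
\end{equation}
where $b>1$, $1/b<\lambda<1$ and the generator $\phi:\R\to\R$ is $\Z$-periodic. Put
$$\alpha=-\log_b\lambda\in(0,1),\qquad D=2-\alpha=2+\log_b\lambda .$$
If $\phi$ is Lipschitz, then $W$ is $\alpha$-H\"older, so the dimension of its graph is at most $D$. Ren and Shen \cite{RS} proved that for integer $b$ and real analytic $\phi$ this bound is attained unless $W$ is real analytic. We extend their dichotomy to real bases and Lipschitz generators.

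Write $\T=\R/\Z$. We call $\phi$ \emph{piecewise $C^d$} if, outside a finite subset of $\T$, it is $C^d$ with bounded derivatives.

\begin{mainthm}
Let $b>1$ be a real number, let $\lambda\in(1/b,1)$ and let $\phi$ be a $\Z$-periodic Lipschitz function. If $1/b$ is an algebraic integer, of degree $d$ say, assume also that $\phi$ is piecewise $C^d$. Then precisely one of the following occurs:
\begin{enumerate}
\item[(i)] $W$ is Lipschitz;
\item[(ii)] the graph of $W$ over every Borel set of positive Lebesgue measure has Hausdorff dimension $D$.
\end{enumerate}
Moreover, for every $b>1$ and every non-constant $\Z$-periodic Lipschitz $\phi$, with no further assumption, {\rm(ii)} holds for all but countably many $\lambda\in(1/b,1)$.
\end{mainthm}

The additional assumption is void if $b$ is rational or transcendental. It is present, for instance, when $b$ is the golden mean, and we have not been able to remove it.

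Alternative (i) is decided by an explicit condition on Fourier coefficients (Lemma~\ref{lem:fourier}). When it holds, $W$ is as smooth as $\phi$. For non-constant $\phi\in C^{1+\eps}$ it holds for finitely many $\lambda$ only (Remark~\ref{rem:smooth}). In case (ii), our proof also shows that the lift of Lebesgue measure to the graph is exact dimensional of dimension $D$.

In particular, the dimension of the Takagi graphs is now determined for all parameters.

\begin{corollary}\label{cor:takagi}
For every real $b>1$ and every $\lambda\in(1/b,1)$, the graph of $\sum_{n\ge0}\lambda^n\dist(b^nx,\Z)$ has Hausdorff dimension $D$.
\end{corollary}

On the H\"older scale, the Lipschitz hypothesis is optimal.

\begin{theorem}\label{thm:holder}
For every integer $b\ge2$, every $\lambda\in(1/b,1)$ and every $\beta\in(0,1)$, there is a $\Z$-periodic $\beta$-H\"older function $\phi$ such that the graph $\Gamma$ of $W|_{[0,1)}$ satisfies
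$$1<\dim_H\Gamma<\dim_B\Gamma=D.$$
\end{theorem}

\medskip
{\bf Historical remarks.}
For box dimension the dichotomy goes back to Kaplan, Mallet-Paret and Yorke \cite{KMY}, and Hu and Lau \cite{HL} established it for all real $b$ and all Lipschitz $\phi$. For Hausdorff dimension, early lower bounds are due to Mauldin and Williams \cite{MW} and to Przytycki and Urba\'nski \cite{PU}. Hunt \cite{Hunt} obtained the value $D$ after inserting random phases.

For integer $b$, Ledrappier \cite{Le} reduced the problem to the dimension of certain projections of the graph measure. This led to the solution for $\phi(x)=\cos2\pi x$ by Bara\'nski, B\'ar\'any and Romanowska \cite{BBR} (for $\lambda$ near $1$) and by Shen \cite{Shen} (for all $\lambda$). Hochman's inverse theorem for entropy \cite{Ho} was then used by B\'ar\'any, Hochman and Rapaport \cite{BHR} for the Takagi functions with $b=2$, and by Ren and Shen \cite{RS} for analytic $\phi$.

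Two recent papers go beyond \cite{RS}. Li, Pan, Tong and Xu \cite[Theorem~F]{LPTX} prove the dichotomy for integer $b$ and $\phi\in C^r$, $r>1$, building on work of Wu \cite{Wu}. Liu \cite{Liu} proves it for all real $b$ and real analytic $\phi$. As reported in \cite{Liu}, Iuzhakov had treated the cosine series for real $b$, even with arbitrary phases. The Main Theorem and Remark~\ref{rem:smooth} contain the dichotomies of \cite{RS}, \cite{LPTX} and \cite{Liu}, and our proof relies on none of them.

\medskip
{\bf Main findings.}
Let $\iota(t)=(b^kt\bmod1)_{k\in\Z}\in\T^\Z$. Let $G$ be the closure of $\iota(\R)$, a compact group with Haar probability measure $m$, and let $S:G\to G$ be the shift, $(S\theta)_k=\theta_{k+1}$. For $\theta\in G$ and $t\in\R$ put
\begin{equation}\label{eq:X}
X_\theta(t)=X^\lambda_\theta(t)=\sum_{k\in\Z}\lambda^k\big(\phi(\theta_k+b^kt)-\phi(\theta_k)\big).
\end{equation}
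These functions are the blow-ups of $W$. They form a cocycle over the translation flow on $G$, so
$$\Phi^t(\theta,y)=\Phi^t_\lambda(\theta,y)=(\theta+\iota(t),\,y+X_\theta(t))$$
is a flow on $G\times\R$. It preserves the infinite measure $m\times\mathrm{Leb}$. Our approach is to deduce the dimension of the graph from the ergodicity of this flow.

\begin{definition}
We say that the \emph{condition (S)} holds if there exist $v\in G$ with $S^kv\to0$ as $k\to+\infty$, an integer $r\ge1$, a constant $c>0$ and a Borel set $E\subset G\times[0,1]$ of positive measure, such that
$$\max_{0\le j\le r}|X_{\theta+jv}(t)-X_{\theta+jv}(t')|\ge c|t-t'|\quad\text{whenever }(\theta,t),(\theta,t')\in E.$$
\end{definition}

In the next three theorems, $b>1$ is real and $\phi$ is $\Z$-periodic and Lipschitz.

\begin{thmA}
Under the assumptions of the first part of the Main Theorem, if $W$ is not Lipschitz then the condition (S) holds.
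\end{thmA}

\begin{thmB}
{\rm(1)} If the condition (S) holds, then $\Phi$ is ergodic.

{\rm(2)} If $\phi$ is not constant, then $\Phi_\lambda$ is ergodic for all but countably many $\lambda\in(1/b,1)$.
\end{thmB}

\begin{thmC}
If $\Phi$ is ergodic, then alternative {\rm(ii)} of the Main Theorem holds.
\end{thmC}

The core of the paper is Theorem B. A non-constant invariant function of $\Phi$ attaches to almost every point of the graph a pattern on the vertical line. This pattern has no translational symmetry, so the difference of two heights can be read off from the two patterns. At small scales the functions $X_{\theta+jv}$, $0\le j\le r$, mostly carry almost the same patterns, and hence they have almost the same increments. It follows that the curve $t\mapsto(X_{\theta+jv}(t))_j$ carries a measure of dimension at most one. Under the condition (S), however, this curve determines the graph of $X_\theta$, whose dimension is larger than one. Theorem C comes from Hopf's ratio ergodic theorem. No inverse theorem, transversality estimate or Ledrappier--Young formula is needed.

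Several ingredients are borrowed. Two-sided series such as \eqref{eq:X} and the Fourier criterion appear in \cite{KMY,MW}. The group $G$, the translations of $G$ that change only the past or follow a conjugate of $b$, and the reduction to an occupation estimate are all used in \cite{Liu}. Lemma~\ref{lem:porous} is essentially in \cite{PU}. Comparing two nearby projections is the main idea of \cite{Wu} and \cite{LPTX}, where it is carried out with additive combinatorics, and the countability argument in Theorem B(2) is modelled on \cite{Wu}. Our way of making the comparison is inspired by essential values of cocycles \cite{Sch} and by the drift argument of Benoist and Quint \cite{BQ}.

\begin{proof}[Proof of the Main Theorem]
Since $D>1$, (i) and (ii) exclude each other. If (i) fails, then Theorems A, B(1) and C give (ii). The last assertion follows from Theorems B(2) and C.
\end{proof}

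\begin{proof}[Proof of Corollary~\ref{cor:takagi}]
The function $\dist(x,\Z)$ is Lipschitz and piecewise $C^d$ for every $d$. For $\theta=0$ and $t\ne0$, the terms of \eqref{eq:X} are non-negative and not all zero. So $W$ is not Lipschitz, by Lemma~\ref{lem:fourier}.
\end{proof}

\medskip
{\bf Problems.}
\begin{enumerate}
\item Let $1/b$ be an algebraic integer and let $\phi$ be non-constant and merely Lipschitz. Is the countable exceptional set of $\lambda$ in the Main Theorem empty?
\item Does the dichotomy have an analogue for generators in the Zygmund class? Theorem~\ref{thm:holder} does not decide this.
\end{enumerate}

\medskip
{\bf Organization.}
Theorem A is proved in \S\ref{sec:S}. After the preparations of \S\ref{sec:prelim} and the covering estimate of \S\ref{sec:cover}, we prove Theorem B in \S\ref{sec:B}. Theorem C is proved in \S\ref{sec:C} and Theorem~\ref{thm:holder} in \S\ref{sec:holder}.

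\section{The condition (S)}\label{sec:S}
Until the end of \S\ref{sec:C}, $\phi$ is $\Z$-periodic and Lipschitz. We write $e(x)=e^{2\pi ix}$, and $|A|$ for the Lebesgue measure of $A$. The set $G\times[0,1]$ carries the probability measure $\mathbb P=m\times\mathrm{Leb}$.

\subsection{The cocycle}
For $\xi=\sum n_kb^k\in\Z[b,b^{-1}]$ put $\chi_\xi(\theta)=e(\sum n_k\theta_k)$. As $\chi_\xi(\iota(t))=e(\xi t)$, this identifies the dual group of $G$ with $\Z[b,b^{-1}]$. Consequently each $\theta_k$ is uniformly distributed, and $\theta_k,\theta_l$ are independent if $b^{k-l}$ is irrational. The flow $\theta\mapsto\theta+\iota(t)$ is minimal and ergodic. The automorphism $S$ satisfies $S\iota(t)=\iota(bt)$, and it is ergodic because $\chi_\xi\circ S=\chi_{b\xi}$.

The $k$-th term of \eqref{eq:X} is at most $\min\{2\|\phi\|_\infty\lambda^k,\ \Lip(\phi)|t|(\lambda b)^k\}$ in modulus. Hence $X_\theta(t)$ is continuous in $(\theta,t)$. Shifting the index gives
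\begin{equation}\label{eq:scale}
X_\theta(t+b^{-k}u)-X_\theta(t)=\lambda^kX_{S^k(\theta+\iota(t))}(u),\qquad k\in\Z,\ t,u\in\R.
\end{equation}
Therefore there is $K>0$ such that for all $\theta,t,t'$,
\begin{equation}\label{eq:holder}
|X_\theta(t)-X_\theta(t')|\le K|t-t'|^\alpha .
\end{equation}
Also, the function
\begin{equation}\label{eq:WX}
X_0(t)-W(t)+W(0)=\sum_{k<0}\lambda^k\big(\phi(b^kt)-\phi(0)\big)
\end{equation}
is Lipschitz, because $\lambda b>1$.

Extend the Fourier coefficients of $\phi$ by $\hat\phi(x)=0$ for $x\notin\Z$, and for $\xi\neq0$ put
$$A(\xi)=\sum_{k\in\Z}\lambda^k\hat\phi(\xi b^{-k}).$$
The series converges because $\hat\phi(n)=O(1/|n|)$. We have $A(b\xi)=\lambda A(\xi)$, and $A(\xi)=0$ unless $\xi\in b^k\Z$ for some $k$.

\begin{lemma}\label{lem:fourier}
The following are equivalent: {\rm(a)} $W$ is Lipschitz; {\rm(b)} $X_\theta(t)=0$ for all $\theta,t$; {\rm(c)} $A(n)=0$ for all integers $n\ne0$. If they fail, then there is $c_0>0$ such that for every $\theta\in G$ and every bounded interval $I$,
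\begin{equation}\label{eq:osc}
\osc_IX_\theta\ge c_0|I|^\alpha .
\end{equation}
\end{lemma}

\begin{proof}
The function $\theta\mapsto X_\theta(t)$ has mean zero, and its Fourier coefficient at $\chi_\xi$, $\xi\neq0$, is $A(\xi)(e(\xi t)-1)$. So (b) and (c) are equivalent. By \eqref{eq:WX}, (b) implies (a).

Suppose that (b) fails. Then the open set $\{\theta:|X_\theta(u)|>c\}$ is non-empty for some $u\in\R$ and $c>0$. By minimality and compactness, all orbit segments of a certain length meet this set. By \eqref{eq:scale} with $k=0$, there is thus $T>0$ such that every $X_\theta$ has oscillation at least $c$ on every interval of length $T$. Given $I$, choose $k$ with $T\le b^k|I|<bT$. Then \eqref{eq:scale} gives $\osc_IX_\theta\ge c\lambda^k\ge c(|I|/bT)^\alpha$. This proves \eqref{eq:osc}, and by \eqref{eq:WX} it shows that (a) fails.
\end{proof}

\begin{remark}\label{rem:smooth}
{\rm If $W$ is Lipschitz, then $X_0=0$, and \eqref{eq:WX} shows that $W$ is $C^r$ or real analytic whenever $\phi$ is. Now let $\phi$ be non-constant and take $n\neq0$ with $\hat\phi(n)\ne0$. As a function of $\lambda$, $A(n)$ is a non-zero Laurent series. If $\phi\in C^{1+\eps}$ with $0<\eps<1$, it converges for $|\lambda|>b^{-1-\eps}$, so it has finitely many zeros in $[1/b,1]$. If no positive power of $b$ is rational, then $A(n)=\hat\phi(n)$, and $W$ is not Lipschitz for any $\lambda$.}
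\end{remark}

\subsection{A criterion}
Given $v\in G$ and $r\ge1$, consider the finite differences
\begin{equation}\label{eq:fk}
f_k(x)=\sum_{j=0}^r(-1)^{r-j}\binom rj\phi(x+jv_k),\qquad x\in\T,\ k\in\Z.
\end{equation}

\begin{lemma}\label{lem:criterion}
Assume that $S^kv\to0$ as $k\to+\infty$. Suppose that there are Lipschitz functions $g_k:\T\to\R$ with $\sum_{k\in\Z}(\lambda b)^k\Lip(g_k)<\infty$, and a Borel set $G'\subset G$ of positive measure, such that for $\theta\in G'$,
$$f_k(\theta_k)=g_k(\theta_k)\ \text{ for all }k,\qquad\text{and}\qquad\sum_{k\in\Z}(\lambda b)^kg_k'(\theta_k)\ne0.$$
Then the condition (S) holds.
\end{lemma}

\begin{proof}
The function $Q_\theta(t)=\sum_k\lambda^k(g_k(\theta_k+b^kt)-g_k(\theta_k))$ is continuous in $(\theta,t)$. For each $\theta$, it has derivative $\sum_k(\lambda b)^kg_k'(\theta_k+b^kt)$ at almost every $t$. The set $E_0=\{(\theta,t)\in G\times[0,1]:\theta+\iota(t)\in G'\}$ has measure $m(G')>0$, and almost every point of it lies in one of the closed sets
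$$E_i=\{(\theta,t):|Q_\theta(t')-Q_\theta(t)|\ge|t'-t|/i\ \text{ whenever }|t'-t|\le1/i\},\qquad i\ge1.$$
Choose $i$ and an interval $J$ of length $1/i$ such that $E=E_0\cap E_i\cap(G\times J)$ has positive measure. If $(\theta,t),(\theta,t')\in E$, then
$$Q_\theta(t)-Q_\theta(t')=\sum_{j=0}^r(-1)^{r-j}\binom rj\big(X_{\theta+jv}(t)-X_{\theta+jv}(t')\big).$$
So the condition (S) holds with $c=2^{-r}/i$.
\end{proof}

\subsection{Proof of Theorem A}
Assume that $W$ is not Lipschitz. By Lemma~\ref{lem:fourier}, $A(n)\ne0$ for some integer $n\ne0$.

\medskip
{\bf Case 1: $1/b$ is not an algebraic integer.}
We first note that $nb^{-j}\notin\Z[b]$ for infinitely many $j\geq0$. Otherwise the sets $nb^{-j}\Z[b]$, for large $j$, would be an increasing chain of ideals in the Noetherian ring $\Z[b]$. Then $nb^{-j-1}\in nb^{-j}\Z[b]$ for some $j$, so $1/b\in\Z[b]$. Dividing this relation by a power of $b$ gives a monic integer equation for $1/b$, contrary to assumption.

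Fix $\xi=nb^{-j}\notin\Z[b]$ with $|\xi|<1$. Then $A(\xi)\ne0$. The subgroup $G_0=\{v\in G:v_k=0\text{ for all }k\ge0\}$ is the annihilator of $\Z[b]$. By duality, there is $v\in G_0$ with $\chi_\xi(v)\ne1$. Clearly $S^kv\to0$. The bounded function $Y(\theta)=\sum_{k<0}(\lambda b)^k\phi'(\theta_k)$ has Fourier coefficient
$$2\pi i\xi\sum_{k<0}\lambda^k\hat\phi(\xi b^{-k})=2\pi i\xi A(\xi)\ne0$$
at $\chi_\xi$. Here we used that $0<|\xi b^{-k}|<1$ for $k\ge0$. Hence $Y(\theta+v)-Y(\theta)\neq0$ on a set of positive measure.

Take $r=1$. Then $f_k=0$ for $k\ge0$, and $\sum_k(\lambda b)^kf_k'(\theta_k)=Y(\theta+v)-Y(\theta)$ almost everywhere. So Lemma~\ref{lem:criterion} applies with $g_k=f_k$.

\medskip
{\bf Case 2: $1/b$ is an algebraic integer of degree $d$.}
For $j\ge1$, the algebraic integer $b^{-j}\in(0,1)$ is irrational. So $d\ge2$, and the coordinates $\theta_k$ are pairwise independent. Put $r=d-1$. The product of the conjugates of $1/b$ is a non-zero integer, so $b$ has a conjugate $\omega$ with $|\omega|^r\le1/b$. Let
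$$v_k=\sqrt2\,\mathrm{Re}(\omega^k)\bmod1 .$$
Every integer relation $\sum n_kb^k=0$ implies $\sum n_k\omega^k=0$, so $v\in G$ by duality. Also $S^kv\to0$.

Let $Z\subset\T$ be the finite set off which $\phi$ is $C^d$, and for $k\geq1$ let $B_k$ be its closed $2k^{-2}$-neighbourhood. If $k$ is large and $\dist(x,Z)\ge k^{-2}$, then the $r$-th difference \eqref{eq:fk} is taken within an interval of smoothness. Hence
\begin{equation}\label{eq:fksmall}
(\lambda b)^k\big(|f_k(x)|+|f_k'(x)|\big)\le C(\lambda b|\omega|^r)^k\le C\lambda^k .
\end{equation}
Put $a_k=(\lambda b)^kf_k'$. By the Borel--Cantelli lemma, $Y(\theta)=\sum_{k\in\Z}a_k(\theta_k)$ converges almost everywhere.

{\bf Claim.} $Y\ne0$ on a set of positive measure.

Suppose that $Y=0$ a.e. Fix a large $k_0$ with $\sum_{k>k_0}|B_k|<1/2$, and let
$$M=\sum_{k\le k_0}\|a_k\|_\infty+\sum_{k>k_0}\sup_{\T\setminus B_k}|a_k|<\infty .$$
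Let $l>k_0$ and $B=\{x:|a_l(x)|>M\}$. By pairwise independence, the event that $\theta_l\in B$ and $\theta_k\notin B_k$ for all $k>k_0$ other than $l$ has measure at least $|B|/2$. On this event $Y\neq0$, so $|B|=0$. Thus $\|a_l\|_{L^1}\le M|B_l|+C\lambda^l$, and the series for $Y$ converges in $L^1$. Each $a_k$ has mean zero, so taking the conditional expectation given $\theta_0$ yields $a_0=0$. This means that $\hat\phi(p)(e(\sqrt2p)-1)^r=0$ for all integers $p\ne0$. Hence $\phi$ is constant, a contradiction. The claim is proved.

By the claim, if $k_1$ is large then
$$G'=\{\theta:Y(\theta)\ne0\text{ and }\theta_k\notin B_k\text{ for all }k>k_1\}$$
has positive measure. For $k\le k_1$ let $g_k=f_k$. For $k>k_1$ let $g_k=h_kf_k$, where $h_k:\T\to[0,1]$ is $k^2$-Lipschitz, vanishes within distance $k^{-2}$ of $Z$ and equals $1$ off $B_k$. By \eqref{eq:fksmall}, $(\lambda b)^k\Lip(g_k)=O(k^2\lambda^k)$ as $k\to+\infty$. So Lemma~\ref{lem:criterion} applies. \qed

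\section{Preliminaries for the proof of Theorem B}\label{sec:prelim}

\subsection{Porosity of level sets}
\begin{lemma}\label{lem:porous}
Given $c_0,K>0$, there are $C,\sigma>0$ with the following property. Suppose that $f:\R\to\R$ satisfies $c_0|I|^\alpha\le\osc_If\le K|I|^\alpha$ for all intervals with $|I|\le1$. Then for every such $I$, every $y\in\R$ and every $\rho>0$,
$$|\{t\in I:|f(t)-y|\le\rho\}|\le C|I|\,(\rho/|I|^\alpha)^\sigma .$$
\end{lemma}

\begin{proof}
Fix an integer $q\ge2$ with $Kq^{-\alpha}\le c_0/4$, and cut $I$ (which we may take closed) into $q$ equal parts. At some point of $I$ we have $|f-y|\ge c_0|I|^\alpha/2$. On the part containing this point, $|f-y|\ge c_0|I|^\alpha/4$. If $\rho<c_0|I|^\alpha/4$, we discard that part and repeat the procedure in each of the others. This can be done $n$ times as long as $\rho<c_0(q^{1-n}|I|)^\alpha/4$, and it leaves a set of measure $(1-1/q)^n|I|$. The lemma follows with $\sigma=-\log(1-1/q)/(\alpha\log q)$.
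\end{proof}

\subsection{Equivariant maps}
Let $\mathcal M$ be the Polish space of sequences $(f_j)_{j\ge0}$ of continuous functions on $\R$, with locally uniform convergence in each coordinate. Fix a compatible metric $\mathsf d\le1$. The group $\R$ acts continuously on $\mathcal M$ by $\tau_a(f_j)_j=(f_j(\cdot-a))_j$. Call $p\in\mathcal M$ \emph{free} if $\tau_ap\ne p$ for all $a\neq0$. The free points form a $G_\delta$ set.

For Borel maps $\Psi,\Psi':G\to\mathcal M$ put $\mathsf d_1(\Psi,\Psi')=\int\mathsf d(\Psi,\Psi')\,dm$. Approximation by simple functions shows that this pseudometric is separable, and that
\begin{equation}\label{eq:transl}
\mathsf d_1(\Psi(\cdot+w),\Psi)\to0\qquad\text{as }w\to0\text{ in }G.
\end{equation}
We call $\Psi$ \emph{$\lambda$-equivariant} if
$$\Psi(\theta+\iota(t))=\tau_{X^\lambda_\theta(t)}\Psi(\theta)\qquad\text{for a.e. }(\theta,t)\in G\times\R.$$

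\begin{lemma}\label{lem:Psi}
If $\Phi_\lambda$ is not ergodic, then there is a $\lambda$-equivariant map $\Psi$ such that $\Psi(\theta)$ is free for a.e. $\theta$.
\end{lemma}

\begin{proof}
Take a bounded invariant Borel function on $G\times\R$ which is not a.e. constant. The flow commutes with translations in $y$. Convolving in $y$ with a sufficiently concentrated smooth probability density, we obtain a non-constant bounded Borel function $\psi_\theta(y)$ which is $L$-Lipschitz in $y$ for some $L$. For each $t$ it satisfies
$$\psi_{\theta+\iota(t)}=\psi_\theta(\cdot-X_\theta(t))\qquad\text{for a.e. }\theta.$$
The function $\osc_\R\psi_\theta$ is invariant under the ergodic flow on $G$, so it is a.e. equal to a constant $o$. If $o=0$, then $\psi$ is a flow-invariant function of $\theta$ alone, hence constant. Thus $o>0$.

Define
$$\Psi(\theta)=\big(y\mapsto\psi_{S^{-j}\theta}(\lambda^jy)\big)_{j\ge0}.$$
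Since $X_{S^{-j}\theta}(b^{-j}t)=\lambda^jX_\theta(t)$ by \eqref{eq:scale}, $\Psi$ is $\lambda$-equivariant. Suppose that $\tau_a\Psi(\theta)=\Psi(\theta)$ with $a\ne0$. Then $\psi_{S^{-j}\theta}$ has period $\lambda^ja$, so its oscillation is at most $L\lambda^j|a|$, which is less than $o$ for large $j$. This happens only for a null set of $\theta$.
\end{proof}

\begin{lemma}\label{lem:stable}
Let $\mathcal K\subset\mathcal M$ be a compact set of free points and let $\kappa>0$. There is $\delta_1>0$ such that, for $p\in\mathcal K$, $p'\in\mathcal M$ and $a,a'\in[-1,1]$,
$$\mathsf d(p,p')<\delta_1\ \text{ and }\ \mathsf d(\tau_ap,\tau_{a'}p')<\delta_1\quad\Longrightarrow\quad|a-a'|<\kappa .$$
\end{lemma}

\begin{proof}
Otherwise, passing to a limit, we find $p\in\mathcal K$ and $a,a'$ with $\tau_ap=\tau_{a'}p$ and $|a-a'|\ge\kappa$. This is impossible because $p$ is free.
\end{proof}

\section{A covering estimate}\label{sec:cover}
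Suppose that $\lambda_0,\dots,\lambda_r\in(1/b,1)$ and $v^0,\dots,v^r\in G$ are given, and put
$$F_{j,\theta}=X^{\lambda_j}_{\theta+v^j}.$$
We call a set $A\subset[0,1]$ \emph{$(\theta,k)$-small} if $\osc_AF_{j,\theta}\le\lambda_j^k$ for $0\le j\le r$. The next proposition says that, in the absence of ergodicity, these $r+1$ functions need hardly more small sets than a single function does.

\begin{proposition}\label{prop:cover}
Assume that $\Phi_\lambda$ is not ergodic, and let $\Psi$ be as in Lemma~\ref{lem:Psi}. For any $r\ge1$ and $\eps>0$ there are an integer $\ell\ge1$ and $\delta>0$ such that the following holds. Let $(\lambda_0,v^0,\Psi_0)=(\lambda,0,\Psi)$. For $1\le j\le r$, let $\Psi_j$ be $\lambda_j$-equivariant, with
\begin{equation}\label{eq:close}
|\lambda_j-\lambda|<\delta,\qquad\limsup_{k\to+\infty}\mathsf d_1\big(\Psi_j(\cdot+S^kv^j),\Psi\big)<\delta .
\end{equation}
Then for every large multiple $N$ of $\ell$ there is a Borel set $Z_N\subset G\times[0,1]$ with $\mathbb P(Z_N)>1-\eps$, whose fibre over each $\theta$ is a union of at most $\lambda^{-(1+\eps)N}$ Borel sets that are $(\theta,N)$-small.
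\end{proposition}

\begin{proof}
We choose the constants in the following order. Take $\ell$ and then $\eta>0$ so that
\begin{equation}\label{eq:const}
6\le\lambda^{-\eps\ell/4},\qquad(2b^\ell)^{(r+1)\eta}\le\lambda^{-\eps\ell/4}.
\end{equation}
By inner regularity, there is a compact set $\mathcal K$ of free points with $m\{\Psi\notin\mathcal K\}<\eps\eta/4$. Let $\delta_1$ be given by Lemma~\ref{lem:stable} for $\kappa=b^{-\ell}/2$. Finally take $\delta$ with $r\delta/\delta_1<\eps\eta/4$ and $\lambda-\delta\ge\lambda^{1+\eps/4}$. Put $\lambda_*=\min_j\lambda_j\geq\lambda^{1+\eps/4}$.

Write $p_{j,k}(\theta,t)=\Psi_j(S^k(\theta+v^j+\iota(t)))$. By equivariance and \eqref{eq:scale}, for almost every $(\theta,t)$,
\begin{equation}\label{eq:equiv}
p_{j,k}(\theta,t)=\tau_{\lambda_j^{-k}F_{j,\theta}(t)}\,p_{j,k}(\theta,0)\qquad\text{for all }j\text{ and all }k\ge0.
\end{equation}
Say that $(\theta,t)$ is \emph{$k$-good} if \eqref{eq:equiv} holds, $p_{0,k}(\theta,t)\in\mathcal K$, and $\mathsf d(p_{j,k}(\theta,t),p_{0,k}(\theta,t))<\delta_1$ for all $j$. The map $(\theta,t)\mapsto S^k(\theta+\iota(t))$ sends $\mathbb P$ to $m$. So by \eqref{eq:close} and Markov's inequality, for large $k$ the set of points which are not $k$-good has measure less than $\eps\eta/2$.

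For $N=n\ell$, let $Z_N$ be the set of points which fail to be $i\ell$-good for at most $\eta n$ of the indices $0\le i<n$. By Markov's inequality again, $\mathbb P(Z_N)>1-\eps$ for large $n$.

Fix $\theta$, and let $A$ be a $(\theta,k)$-small Borel set. Cutting the range of each $F_{j,\theta}|_A$ into at most $2b^\ell$ intervals, we can split $A$ into at most $(2b^\ell)^{r+1}$ sets that are $(\theta,k+\ell)$-small.

{\bf Claim.} If $(\theta,t)$ is $k$-good for all $t\in A$, then $3\lambda_*^{-\ell}$ sets suffice.

Indeed, let $t,t'\in A$ and $a_j=\lambda_j^{-k}(F_{j,\theta}(t')-F_{j,\theta}(t))\in[-1,1]$. By \eqref{eq:equiv}, $p_{j,k}(\theta,t')=\tau_{a_j}p_{j,k}(\theta,t)$. Lemma~\ref{lem:stable}, with $p=p_{0,k}(\theta,t)$ and $p'=p_{j,k}(\theta,t)$, gives
$$|a_j-a_0|<b^{-\ell}/2\le\lambda_*^\ell/2 .$$
Now split $A$ by cutting only the range of $F_{0,\theta}|_A$, into at most $3\lambda_*^{-\ell}$ intervals of length $\lambda^k\lambda_*^\ell/2$. If $t,t'$ lie in the same piece, then $|a_0|\le\lambda_*^\ell/2$, so $|a_j|\le\lambda_*^\ell\le\lambda_j^\ell$ for every $j$. This proves the claim.

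Split the fibre of $Z_N$ into at most $2^n$ parts according to the set of indices $i<n$ at which $i\ell$-goodness fails. By \eqref{eq:holder}, each part is a union of at most $C$ sets that are $(\theta,0)$-small, where $C$ is independent of $\theta$ and $n$. Refine these successively at $k=0,\ell,\dots,(n-1)\ell$, using the claim at the good indices. By \eqref{eq:const}, the total number of $(\theta,N)$-small sets obtained is at most
$$C\,2^n(3\lambda_*^{-\ell})^n(2b^\ell)^{(r+1)\eta n}\le C\lambda^{-(1+3\eps/4)N}.$$
For large $N$ this is less than $\lambda^{-(1+\eps)N}$.
\end{proof}

\section{Proof of Theorem B}\label{sec:B}

\subsection{Varying the phase}
\begin{proof}[Proof of Theorem B(1)]
Let $v,r,c,E$ be as in the condition (S). Then $X$ is not identically zero. By \eqref{eq:holder} and \eqref{eq:osc}, Lemma~\ref{lem:porous} applies to all the $X_\theta$ with the same $C$ and $\sigma$. Fix $0<\eps<\min\{\mathbb P(E),(1-\alpha)\sigma\}$.

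Suppose that $\Phi$ is not ergodic. Apply Proposition~\ref{prop:cover} with $\lambda_j=\lambda$, $v^j=jv$ and $\Psi_j=\Psi$. The hypothesis \eqref{eq:close} holds by \eqref{eq:transl}, since $S^kv\to0$.

Let $\rho=\lambda^N$. A $(\theta,N)$-small subset of the fibre of $E$ over $\theta$ lies in an interval of length $\rho/c$, by the condition (S), and $X_\theta$ varies by at most $\rho$ on this subset. By Lemma~\ref{lem:porous}, its measure is at most $C'\rho^{1+(1-\alpha)\sigma}$. Therefore
$$0<\mathbb P(E)-\eps\le\mathbb P(E\cap Z_N)\le C'\rho^{(1-\alpha)\sigma-\eps}.$$
The right hand side tends to $0$ as $N\to\infty$, a contradiction.
\end{proof}

\subsection{Varying $\lambda$}
The following lemma takes the place of the condition (S).

\begin{lemma}\label{lem:analytic}
Let $\phi$ be non-constant, $\lambda\in(1/b,1)$ and $\eta>0$. There are a compact set $U\subset G$ with $m(U)>1-\eta/2$, an integer $r\ge1$ and $\delta_0>0$ with the following property. For any distinct $\lambda_0,\dots,\lambda_r\in(\lambda-\delta_0,\lambda+\delta_0)$ there is $c>0$ such that
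$$\max_{0\le j\le r}|X^{\lambda_j}_\theta(u)|\ge c\qquad\text{for all }\theta\in U\text{ and }1/b\le|u|\le1 .$$
\end{lemma}

\begin{proof}
Since $\phi$ is Lipschitz and non-constant, it has a non-zero derivative on a set of positive measure. So there are $B\subset\T$ with $|B|>0$ and $w_0>0$ such that $\phi(x+w)\ne\phi(x)$ for $x\in B$ and $0<|w|\le w_0$. As $S$ is ergodic, almost every $\theta$ has $\theta_k\in B$ for some $k$ with $b^k\le w_0$. Let $U$ be a compact set of such $\theta$ with $m(U)>1-\eta/2$.

For $\theta\in U$ and $1/b\le|u|\le1$, the Laurent series $z\mapsto X^z_\theta(u)$ converges in the annulus $1/b<|z|<1$ and has a non-zero coefficient. These holomorphic functions form a compact family for locally uniform convergence. Fix a closed disc of centre $\lambda$ and radius $\delta_0$ inside the annulus. By Hurwitz's theorem, the number of zeros in this disc is bounded over the family, by $r$ say. Hence $\max_j|X_\theta^{\lambda_j}(u)|$ is a positive continuous function of $(\theta,u)$ on a compact set.
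\end{proof}

\begin{proof}[Proof of Theorem B(2)]
Suppose that $\Phi_\lambda$ is non-ergodic for uncountably many $\lambda$. For each of them choose $\Psi^\lambda$ by Lemma~\ref{lem:Psi}. By separability, one of the pairs $(\lambda,\Psi^\lambda)$ is a limit of other such pairs. Fix this $\lambda$. Since $\lambda b>1$, we can choose $\eps,\eta\in(0,1/2)$ so that
$$\gamma:=\lambda^{-(1+\eps)}b^{-1}e^{H(\eta)}\lceil b\rceil^\eta<1,\qquad H(\eta)=-\eta\log\eta-(1-\eta)\log(1-\eta).$$
Take $U,r,\delta_0$ from Lemma~\ref{lem:analytic}, and then $\ell,\delta$ from Proposition~\ref{prop:cover} with $\Psi=\Psi^\lambda$. There are distinct $\lambda_0=\lambda,\lambda_1,\dots,\lambda_r$ within distance $\delta_0$ of $\lambda$ such that \eqref{eq:close} holds with $v^j=0$ and $\Psi_j=\Psi^{\lambda_j}$. Let $c$ and $Z_N$ be the resulting constant and sets.

Let $J(\theta,t)=\{0\le k<N:S^k(\theta+\iota(t))\notin U\}$. By Markov's inequality, the set $Z_N'=\{(\theta,t):\#J(\theta,t)\le\eta N\}$ has measure at least $1/2$.

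Let $A$ be a $(\theta,N)$-small Borel set. Suppose that $t,t'\in A$ and $b^{-k-1}<|t-t'|\le b^{-k}$, where $0\le k<N$ and $k\notin J(\theta,t)$. By \eqref{eq:scale} and Lemma~\ref{lem:analytic}, $c\lambda_j^k\le\lambda_j^N$ for some $j$. So $k\ge N-C_0$, for an integer $C_0$ independent of $N$.

Now fix $J$ and consider $A_J=\{t\in A:J(\theta,t)=J\}$. Let $k<N-C_0$, and take a subset of $A_J$ of diameter at most $b^{-k}$. If $k\notin J$, we have just seen that its diameter is at most $b^{-k-1}$. If $k\in J$, it splits into $\lceil b\rceil$ sets of diameter at most $b^{-k-1}$. By induction on $k$,
$$|A_J|\le\lceil b\rceil^{\#J}b^{-N+C_0}.$$
There are at most $e^{H(\eta)N}$ sets $J$ with $\#J\le\eta N$. Summing over these and over the small sets given by Proposition~\ref{prop:cover}, we obtain
$$0<1/2-\eps\le\mathbb P(Z_N\cap Z_N')\le b^{C_0}\gamma^N .$$
This is false for large $N$.
\end{proof}

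\section{Proof of Theorem C}\label{sec:C}
Throughout this section $\Phi$ is ergodic. Put
$$P_\theta(T,\rho)=|\{t\in[-T,T]:|X_\theta(t)|\le\rho\}|,\qquad p_\theta(\rho)=P_\theta(1,\rho).$$

\subsection{Occupation times}
We use Hopf's ratio ergodic theorem \cite{Hopf}: if $\Phi$ is a conservative ergodic flow preserving a $\sigma$-finite measure, and $f,g$ are integrable with $g\ge0$ and $\int g>0$, then almost everywhere
$$\lim_{T\to\infty}\frac{\int_0^Tf\circ\Phi^t\,dt}{\int_0^Tg\circ\Phi^t\,dt}=\frac{\int f}{\int g}.$$
Applying it also to the reversed flow, we may replace $[0,T]$ by $[-T,T]$.

\begin{lemma}\label{lem:occ}
For every $h<1$, $m\{\theta:p_\theta(\rho)\ge\rho^h\}\to0$ as $\rho\to0$.
\end{lemma}

\begin{proof}
We first check that $\Phi$ is conservative. The function $(\theta,y)\mapsto|\{t\in\R:|y+X_\theta(t)|\le1\}|$ is invariant, so it is a.e. equal to a constant $M\le\infty$. Integrating over $|y|\le KT^\alpha+1$ and using \eqref{eq:holder}, we get $4T\le2M(KT^\alpha+1)$ for all $T>0$. So $M=\infty$. On the dissipative part of a flow, the time spent in a set of finite measure is a.e. finite. Hence the dissipative part is null.

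Apply Hopf's theorem to the indicator functions of the sets $G\times I$, with $I$ an interval with rational endpoints. For a.e. $\theta$ there is $y$ such that all the ratios converge at $(\theta,y)$. Approximating $[y-\lambda,y+\lambda]$ and $[y-1,y+1]$ from inside and outside by rational intervals, we obtain
$$\lim_{T\to\infty}\frac{P_\theta(T,\lambda)}{P_\theta(T,1)}=\lambda\qquad\text{for a.e. }\theta.$$
By \eqref{eq:scale},
$$R_k(\theta):=\frac{p_\theta(\lambda^{k+1})}{p_\theta(\lambda^k)}=\frac{P_{S^k\theta}(b^k,\lambda)}{P_{S^k\theta}(b^k,1)}.$$
Since $S$ preserves $m$, $R_k\to\lambda$ in measure. Define $s_k\in[0,1]$ by $\lambda^{s_k}=\max\{\lambda,R_k\}$. Then $s_k\to1$ in $L^1(m)$, and so do the averages $(s_0+\dots+s_{n-1})/n$. As $p_\theta(\lambda^n)\le2\lambda^{s_0+\dots+s_{n-1}}$ and $p_\theta$ is monotone, the lemma follows.
\end{proof}

\subsection{From occupation times to the graph}
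For $C^1$ generators this step is \cite[Theorem~3.1]{Liu}. The argument needs only \eqref{eq:scale} and \eqref{eq:holder}, and we include it for completeness.

\begin{proof}[Proof of Theorem C]
By \eqref{eq:WX}, a bi-Lipschitz shear maps the graph of $W$ onto that of $X_0$, so we work with $X_0$. The upper bound $D$, even for box dimension over bounded sets, follows from \eqref{eq:holder}.

Fix $h\in(0,1)$. By Lemma~\ref{lem:occ}, there is $\ell$ such that $2\lambda^{h^2\ell}\le\lambda^{h^3\ell}$ and
$$U=\{\theta:2p_\theta((K+1)\lambda^\ell)<\lambda^{h\ell}\}$$
has measure greater than $h$. The set $U$ is open, since $p_\theta(\rho)$ is upper semicontinuous in $\theta$. Call $j$ a \emph{good time} for $t$ if $\iota(b^{j\ell}t)\in U$.

For a.e. $t$, the sequence $(\iota(b^{j\ell}t))_{j\ge0}$ is equidistributed in $G$. Indeed, for $\xi\ne0$ the average $n^{-1}\sum_{j<n}e(\xi b^{j\ell}t)$ has mean square $O(1/n)$ on bounded intervals. So it tends to $0$ a.e. along the squares, and hence along all $n$.

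Write $N=N(n)=\lfloor n/\alpha\rfloor$. Let $E_{n_0}$ be the set of $t$ which, for every $n\ge n_0$, have at least $h(N-n)$ good times in $[n,N)$. Apply equidistribution to a continuous function $0\le f\le1_U$ with $\int f\,dm>h$. Since $N/n\to1/\alpha>1$, we see that the increasing sets $E_{n_0}$ exhaust $\R$ up to a null set.

Let $\mathcal D_j$ be the partition of $\R$ into dyadic intervals whose length lies in $(b^{-j\ell}/2,b^{-j\ell}]$. Fix $n\ge n_0$, $I\in\mathcal D_n$ and $y\in\R$, and put $\rho=b^{-n\ell}\le\lambda^{N\ell}$. For $J\subset\{n,\dots,N-1\}$, let $Z_J$ be the set of $t\in I$ such that $|X_0(t)-y|\le\rho/2$ and every $j\in J$ is a good time for $t$. Let $Z_J^j$ be the union of the members of $\mathcal D_j$ which meet $Z_J$.

Suppose that $j\in J$ and that $I'\in\mathcal D_j$ contains a point $t\in Z_J$. Every $t'\in I'\cap Z_J^{j+1}$ satisfies $|t'-t|\le b^{-j\ell}$ and
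$$|X_0(t')-X_0(t)|\le\rho+K\lambda^{(j+1)\ell}\le(K+1)\lambda^{(j+1)\ell}.$$
By \eqref{eq:scale},
$$|I'\cap Z_J^{j+1}|\le b^{-j\ell}\,p_{\iota(b^{j\ell}t)}((K+1)\lambda^\ell)\le\lambda^{h\ell}|I'|.$$
It follows that $|Z_J|\le\lambda^{h\ell\#J}\rho$. Summing over the at most $2^{N-n}$ sets $J$ with $\#J\ge h(N-n)$, we get
$$|\{t\in I\cap E_{n_0}:|X_0(t)-y|\le\rho/2\}|\le\rho\,(2\lambda^{h^2\ell})^{N-n}\le C\rho^{1+h^3(1-\alpha)}.$$
Thus the lift of $\mathrm{Leb}|_{E_{n_0}}$ to the graph gives mass $O(\rho^{1+h^3(1-\alpha)})$ to every small ball of radius $\rho$. A Borel set of positive measure meets some $E_{n_0}$ in positive measure. By the mass distribution principle, the graph over it has Hausdorff dimension at least $1+h^3(1-\alpha)$. Letting $h\to1$ proves (ii).

By the density theorem, the same estimate shows that the lift of Lebesgue measure has lower local dimension at least $D$ almost everywhere. Its upper local dimension is a.e. at most the upper box dimension of the graph, so it is exact dimensional.
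\end{proof}

\section{H\"older generators}\label{sec:holder}
The generator below is a devil's staircase with small support. For most $x$, the sequence $(\phi(b^kx))_k$ then carries too little information to fill the vertical direction.

\begin{proof}[Proof of Theorem~\ref{thm:holder}]
We may assume that $\beta>\alpha$. Choose $q=b^p\geq3$ with $\log(q-1)/\log q\ge\beta$. Let $\kappa:[0,1]\to[0,1]$ be the distribution function of a random number whose base $q$ digits are independent and uniform in $\{1,\dots,q-1\}$. It is $\beta$-H\"older, and it is constant on each $q$-adic interval whose last digit is $0$. Let $\psi=\kappa(1-\kappa)$ on $[0,1]$ and $\psi=0$ elsewhere. For a large integer $L>2p$, define the $\Z$-periodic function $\phi$ by
$$\phi(x)=\psi(b^Lx-1),\qquad0\le x<1 .$$
Then $\phi$ is $\beta$-H\"older, non-negative and not identically zero, and $\phi(0)=0$. Since $\beta>\alpha$, $W$ is $\alpha$-H\"older.

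\medskip
{\bf Lower bounds.}
Fix $x\in(0,1)$ with $\phi(x)>0$, and let $x_0\in b^{-k}\Z$ with $k\geq0$. For $j\ge1$,
\begin{align*}
W(x_0+b^{-k-j}x)-W(x_0)&\ge\lambda^kW(b^{-j}x)-C\sum_{n<k}\lambda^nb^{\beta(n-k-j)}\\
&\ge\lambda^k\big(\lambda^j\phi(x)-C'b^{-\beta j}\big).
\end{align*}
The last bracket is positive for a fixed large $j$. Hence $\osc_IW\ge c_0|I|^\alpha$ for all intervals with $|I|\le1$. This gives $\dim_B\Gamma=D$. By Lemma~\ref{lem:porous} and the mass distribution principle, it also gives $\dim_H\Gamma\ge1+(1-\alpha)\sigma>1$.

\medskip
{\bf Upper bound.}
Let $x_1x_2\cdots$ be the base $b$ digits of $x\in[0,1)$. We have $\phi(b^kx)=0$ unless $x_{k+1}\cdots x_{k+L}$ is the word $w=0^{L-1}1$. If it is, cut the subsequent digits into blocks of length $p$, and let $u_1,\dots,u_j$ ($0\le j\le\infty$) be the blocks preceding the first zero block. We call $wu_1\cdots u_j$ the \emph{episode} at $k$. It determines $\phi(b^kx)$. The word $w$ cannot overlap itself. Nor can it start inside $u_i$ with $i<j$, since $u_{i+1}$ would then be zero. So consecutive episodes share at most $p$ digits.

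Fix $\eps>0$ with $2\eps<\alpha(1-\alpha)$. Let $B_N$ be the set of $x$ whose episodes at positions $k<N$ have total length greater than $\eps N$. By a \emph{list} we mean a choice, for some of the positions $k<N$, of a word consisting of $w$ followed by finitely many non-zero blocks. If $\ell$ denotes the total length of a list and $\nu$ its number of words, then for $s,a>0$,
\begin{equation}\label{eq:gen}
\sum_{\text{lists}}s^\ell a^\nu=\Big(1+a\sum_{j\ge0}(q-1)^js^{L+pj}\Big)^N .
\end{equation}

Taking $s=1/b$ and $a=1$, we see that the number of lists with $\ell\le\eps N$ is at most $b^{\eps N}(1+qb^{-L})^N$. For large $L$ this is at most $b^{2\eps N}$. If $x\notin B_N$, its list of episodes determines $W(x)$ up to $O(\lambda^N)$. So the graph over $[0,1)\setminus B_N$ is covered by $O(b^{2\eps N}\lambda^{-N})$ squares of side $\lambda^N$. Hence the graph over the complement of $\limsup B_N$ has Hausdorff dimension at most $1+2\eps/\alpha<D$.

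If $x\in B_N$, read its episodes in order, adding one copy of $w$ or one block at a time, and stop as soon as the total length exceeds $\eps N$. This produces a list with $\eps N<\ell\le\eps N+L$, which prescribes at least $\ell-p\nu$ of the first $2N+L$ digits of $x$. Fix $z>1$, independent of $L$, with $(q-1)z^p<q$. In particular $z<b$. By \eqref{eq:gen} with $s=z/b$ and $a=q$, the set $B_N$ is covered by $b$-adic intervals of level $2N+L$ whose total length is at most
$$z^{-\eps N}\big(1+C(z/b)^L\big)^N,$$
where $C$ does not depend on $L$. For large $L$, this is at most $b^{-\gamma N}$ for some $\gamma>0$. As $W$ is $\alpha$-H\"older, the graph over $B_N$ is then covered by $O(b^{2N(D-\gamma/2)})$ squares of side $b^{-2N}$. So the graph over $\limsup B_N$ has Hausdorff dimension at most $D-\gamma/2$. Together, the two bounds give $\dim_H\Gamma<D$.
\end{proof}

\end{document}
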